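# The constant Q-curvature problem: nonexistence, negative mass, and noncompactness in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k\ge2$ and $n>2k$. On every closed $n$-manifold we find a $C^{2k}$-open, $C^{k-1}$-dense set of metrics that are not conformal to any metric of constant $Q$-curvature of order $2k$. We also give a counterexample to existence in dimension four. We then show that the mass of a GJMS operator with positive Green function can be negative, and that this produces smooth counterexamples to compactness in every dimension $n>2k$.

## 1. Introduction

Let $(M^n,g)$ be closed and connected. Except in Theorem B, we assume $k\ge2$ and $n>2k$, and we put
$$\sigma=n-2k,\qquad p=\frac{n+2k}{n-2k}.$$
Let $P_g=(-\Delta_g)^k+\cdots$ be the GJMS operator, so that $P_g1=\frac\sigma2Q_g$. Up to scaling, the conformal metrics $u^{4/\sigma}g$ of constant $Q$-curvature are the solutions of
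$$P_gu=cu^p,\qquad u>0,\qquad c\in\{-1,0,1\}.\tag{1}$$
For $k=1$ this is the Yamabe problem. It always has a solution. Off the round conformal class, a positive Green function has positive mass, and the solution set for $c=1$ is compact when $n\le24$. The higher-order theory has sought analogues of these three facts, usually under the hypothesis
$$\ker P_g=0\quad\text{and the Green function } G_g \text{ is positive.}\tag{H}$$

**Known existence results.** In dimension four, Djadli and Malchiodi [DM], extending work of Chang and Yang, proved existence when the Paneitz kernel consists of the constants and $\int Q$ is not a positive integer multiple of its value on the sphere. For $k=2$ and $n\ge5$, existence holds when the Yamabe invariant and the Paneitz operator are positive [GM, HY, GHL, Li]. For general $k$ there are existence theorems under positivity assumptions [MV, MN]. To my knowledge, no closed conformal manifold without a solution was known.

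**Known compactness results.** Assume (H) and positivity of the mass. Gong, Kim and Wei [GKW1] proved compactness for $k=2$, $n\le24$ and for $k=3$, $n\le26$. After work of Mazumdar and Premoselli [MP], they found the sharp dimension for every $k$ [GKW2, GKW3]. It is always at least $2k+16$, and the known noncompact examples outside the round class lie above it.

For $k=2$, the mass hypothesis follows from (H) if the Yamabe invariant is positive and the class is not the round one [ALL, GKW1]. It is asked in [GKW1, Remark 1.2] whether the Yamabe condition can be removed. For $k\ge3$, positivity of the mass remains an assumption in [GKW1, MP, GKW3].

We show that all three facts fail.

**Theorem A.** *Let $k\ge2$, and let $M$ be any closed manifold of dimension $n>2k$. There is a set of smooth metrics on $M$, open in the $C^{2k}$ topology and dense in the $C^{k-1}$ topology, none of which is conformal to a metric of constant $Q$-curvature.*

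In particular there are counterexamples on $S^n$ with positive Yamabe invariant. For $k\ge3$ their sectional curvatures can be arbitrarily close to $1$.

**Theorem B.** *The product of two surfaces of genus two carries a conformal class with no metric of constant fourth-order $Q$-curvature.*

Let $\Gamma(x)=\gamma|x|^{-\sigma}$ be the fundamental solution of $(-\Delta)^k$. On a ball where $g$ is Euclidean, $H(x,y)=G_g(x,y)-\Gamma(x-y)$ is smooth. The *mass* is $m_g(x)=H(x,x)$.

**Theorem C.** *For all $k\ge2$ and $n>2k$ there is a closed $n$-manifold with smooth metrics $g$ and $\tilde g$, both satisfying (H), such that:*

1. *$g$ is Euclidean near a point at which its mass is negative;*
2. *$P_{\tilde g}u=u^p$ has an $L^\infty$-unbounded sequence of smooth positive solutions.*

*The manifold is not a sphere. For $k\ge3$, both metrics have positive Yamabe invariant.*

Thus the mass hypothesis cannot be dropped from the compactness theorems for any $k\ge2$, in any dimension. Part 2 follows from part 1 and a general principle.

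**Theorem D.** *Suppose $g$ satisfies (H), is Euclidean near $o$, and $m_g(o)<0$. Then $g$ can be changed in any neighbourhood of $o$ to a smooth metric $\tilde g$ satisfying (H) for which $P_{\tilde g}u=u^p$ has an $L^\infty$-unbounded sequence of positive solutions. Positivity of the Yamabe invariant can be preserved.*

The classes in Theorem A contain metrics of negative $Q$-curvature, so the theorem says nothing about existence under (H). The operators in Theorem C have a negative eigenvalue. I do not decide whether (H) together with coercivity forces nonnegative mass.

The common tool is that rapid oscillations of the metric replace $P_g$ by $P_g-b^2$, for any smooth function $b$. This idea is in the spirit of Lohkamp's curvature-decreasing deformations and of the Isaacson–Burnett high-frequency limit in relativity.

## 2. Tools

When comparing metrics, we multiply each operator by the ratio of the volume forms. All operators are then symmetric for one fixed measure. This changes neither kernels nor Green functions.

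### 2.1. Standard facts

In coordinates, $P_g$ is a sum of terms $c(g)\,\partial^{\beta_1}g\cdots\partial^{\beta_r}g\,\partial^\alpha$ with $2k$ derivatives in total. In $\int vP_gu$, at most one factor of each term has more than $k$ derivatives. Integrating by parts, we can write this integral locally as
$$\int\sum_{|\alpha|,|\beta|\le k}a_{\alpha\beta}(g,\dots,\partial^kg)\,\partial^\alpha u\,\partial^\beta v,\tag{2}$$
where each term of $a_{\alpha\beta}$ contains $2k-|\alpha|-|\beta|$ derivatives.

For uniformly positive metrics bounded in $C^k$, the coefficients in (2) are bounded and the leading ones are equicontinuous. Gårding's inequality and $L^r$ theory [DK] therefore give, uniformly,
$$\|u\|_{H^k}^2\le C\big(\langle P_gu,u\rangle+C\|u\|_2^2\big),\qquad \|u\|_{W^{k,r}}\le C_r(\|P_gu\|_r+\|u\|_2)\quad(2\le r<\infty).\tag{3}$$
For $k=1$, (2) shows that positivity of the Yamabe invariant is a $C^1$-open condition.

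Suppose $P_g-V+(\text{a smoothing operator})$ is symmetric and invertible, with $V$ smooth. Its inverse $R$ has a kernel $R(x,y)\sim\gamma\, d(x,y)^{-\sigma}$ at the diagonal, with $j$-th derivatives $O(d^{-\sigma-j})$. Where $g$ is Euclidean and $V=0$, the difference $R-\Gamma$ is smooth. These statements are uniform in compact families.

On a small ball $B=B(y,\varrho)$, let $\|f\|_{(j)}$ be the $C^{j,1/2}$ norm after rescaling $B$ to unit size. For $F$ supported in $B$, the kernel bounds and Schauder estimates give
$$\|RF\|_{(2k)}\le C\varrho^{2k}\|F\|_{(0)},\qquad |\nabla^jRF(x)|\le \frac{C\varrho^n\|F\|_{(0)}}{(\varrho+d(x,y))^{\sigma+j}}\quad(j\le2k).\tag{4}$$
Let $D$ be a differential operator supported in $B$ with $\|Df\|_{(0)}\le a\varrho^{-2k}\|f\|_{(2k)}$. For small $a$, a Neumann series gives
$$(R^{-1}+D)^{-1}=R-R(1+DR)^{-1}DR,\tag{5}$$
and $(1+DR)^{-1}$ has norm at most $2$ for $\|\cdot\|_{(0)}$.

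### 2.2. The second variation

A symmetric tensor is *TT* if it is trace-free and divergence-free. If $W$ is an algebraic Weyl tensor, then
$$\chi(|x|)\,W_{iajb}\,x^ax^b\tag{6}$$
is TT on $\mathbb R^n$ for every radial function $\chi$. The next lemma is the flat counterpart of formulas of Matsumoto [Mat] and of [GKW2].

**Lemma 1.** *For a TT tensor $h$ on $\mathbb R^n$, we have $P_{e^{ah}}1=a^2q(h)+O(a^3)$ with $q$ quadratic. There is $\kappa=\kappa(n,k)>0$ such that*
$$\int q(h)=-\kappa\int|\nabla^kh|^2$$
*whenever $h$ is periodic or compactly supported.*

*Proof.* By $O(n)$-invariance, the linear term is a combination of $\Delta^k\operatorname{tr}h$ and $\Delta^{k-1}\operatorname{div}\operatorname{div}h$, so it vanishes. By Plancherel's theorem it suffices to treat a plane wave $h=e\cos(\xi\cdot x)$.

Let $r^{-2}(dr^2+g_r)$ be the formal Poincaré metric of $g=e^{ah}$, and let $\psi=\log(dv_{g_r}/dv_g)$. The Einstein equations [FG] give $g_r=I+a\Theta(r)h+O(a^2)$, where $\Theta(0)=1$ and
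$$\Theta''-\frac{n-1}r\Theta'=|\xi|^2\Theta,\qquad \psi''-\frac{\psi'}r=-\frac14|g_r'|^2.$$
Write $\Theta=\sum\theta_jr^{2j}$. Then $\theta_j=|\xi|^2\theta_{j-1}/(2j(2j-n))$ has sign $(-1)^j$ for $j\le k$. Since $k\ge2$, the coefficient of $r^{2k-2}$ in $(\Theta')^2$ is nonzero with sign $(-1)^k$. We have $\psi=O(a^2)$. The mean of its $r^{2k}$ coefficient is therefore $(-1)^{k+1}c\,a^2|\xi|^{2k}|e|^2+O(a^3)$, with $c=c(n,k)>0$.

By [GZ], $P_gf$ is computed as follows. Choose $F$ even in $r$, with $F|_{r=0}=f$, such that
$$F''+\frac{1-2k}rF'+\psi'F'+\frac{\sigma\psi'}{2r}F+\Delta_{g_r}F=O(r^{2k-2}).$$
The coefficient of $r^{2k-2}$ is then a positive universal multiple of $(-1)^kP_gf$. For $f=1$ we have $F=1+O(a^2)$. The first two terms together contribute nothing to that coefficient, the third is $O(a^4)$, and the last has mean $O(a^3)$. The fourth term gives the assertion. ∎

### 2.3. Realizing potentials

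**Proposition 2.** *Let $g$ be a metric and $b\in C^\infty(M)$. There are metrics $g_\lambda$, with the volume form of $g$ and equal to $g$ outside $\operatorname{supp}b$, such that as $\lambda\to\infty$:*

- *$g_\lambda$ is bounded in $C^k$ and tends to $g$ in $C^{k-1}$;*
- *$P_{g_\lambda}v\to(P_g-b^2)v$ in $H^{-k}$ for every smooth $v$.*

*The construction is continuous, and the convergence uniform, in compact smooth families $(g,b)$. If $n=4$ and $k=2$, the second conclusion is replaced by $P_{g_\lambda}v\to P_gv$ and $Q_{g_\lambda}\to Q_g-b^2$ in $H^{-2}$.*

*Proof.* Choose finitely many functions $\chi_i$, supported in charts, with $\sum\chi_i^2=1$. Let $\phi_i$ be constant multiples of coordinate functions such that $|d\phi_i|\ne|d\phi_j|$ on overlaps of the supports. On each chart choose a trace-free tensor $e_i$ with
$$e_i(\nabla\phi_i,\cdot)=0,\qquad \kappa|d\phi_i|^{2k}|e_i|^2=2.$$
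Put $g_\lambda=g\,e^{h}$, where $h=\lambda^{-k}\sum_ib\chi_ie_i\cos(\lambda\phi_i)$. The first conclusion is clear.

Expand $P_{g_\lambda}v$ in $h$. Each term carries at most $2k$ derivatives, so terms of degree at least three are $O(\lambda^{-k})$.

The linear terms are sums of $\lambda^je^{\pm\sqrt{-1}\lambda\phi_i}$ times fixed smooth functions, with $j\le k$. The terms with $j=k$ vanish by the conditions on $e_i$. The others are $O(\lambda^{-1})$ in $H^{-k}$.

The quadratic terms are bounded. Their oscillating parts have nonstationary phases $2\phi_i$ or $\phi_i\pm\phi_j$. By Lemma 1 the quadratic terms therefore converge weakly in $L^2$ to $-b^2v$, and hence strongly in $H^{-k}$.

For $n=4$, the operator $P$ has no term of order zero, so its quadratic terms tend to zero. The same expansion applies to $Q=-\Delta J+2J^2-2|A|^2$, where $A$ is the Schouten tensor and $J=\operatorname{tr}A$. For a TT wave $h$, the quadratic part of $Q$ has the same mean as $-\frac18|\Delta h|^2$. This replaces Lemma 1. ∎

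By symmetry, if $u_\lambda\rightharpoonup u$ in $H^k$, then $P_{g_\lambda}u_\lambda\to(P_g-b^2)u$ as distributions. If moreover $P_{g_\lambda}u_\lambda$ is bounded in $L^\infty$, then $u_\lambda\to u$ uniformly, by (3).

## 3. Proof of Theorem A

Fix any metric $g$ and a constant $V_0>\max(0,\max P1)$. Put $L_0=P-V_0$, so that $L_01<0$.

**Lemma 3.** *There are a closed hypersurface $\Sigma$, a constant $C$, and smooth functions $f_\delta$ for small $\delta>0$, such that $d_\Sigma=\operatorname{dist}(\cdot,\Sigma)$ satisfies*
$$C^{-1}d_\Sigma^2-C\delta^2\le f_\delta\le C(d_\Sigma^2+\delta^2),\qquad L_0f_\delta\ge1-C\delta^{-1}\mathbf 1_{\{d_\Sigma\le\delta\}}.$$

*Proof.* **Step 1: a Euclidean profile.** Let $S\subset\mathbb R^n$ be the unit sphere, and write $\langle x\rangle=(1+|x|^2)^{1/2}$. We construct a radial function $\Psi\ge0$ of class $C^{2k-2,1}$ that vanishes exactly on $S$, has $\Psi''(1)>0$, and satisfies off $S$
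$$(-\Delta)^k\Psi\ge c\langle x\rangle^{-n-1},\qquad|\nabla^j(\Psi-1)|\le C\langle x\rangle^{-\sigma-1-j}\quad(j\le2k).\tag{7}$$

Let $I(r)$ be the mean of $|x-y|^{-\sigma}$ over $y\in S$, where $r=|x|$. This single-layer potential is $C^{2k-2,1}$. In particular it is $C^2$, because $k\ge2$. Superharmonicity of $|x|^{-\sigma}$ gives $I(1)\le1$. For $\theta,y\in S$ we have $|r\theta-y|^2\ge r|\theta-y|^2$, so $I(r)\le I(1)r^{-\sigma/2}$. With $\alpha_0=I(1)/2$,
$$\alpha_0r^{-\sigma}-I(r)+\alpha_0\ge\alpha_0(1-r^{-\sigma/2})^2,\tag{8}$$
and both sides vanish at $r=1$.

Let $\omega$ be the probability density proportional to $\langle x\rangle^{-n-1}$, and let $\omega_t=t^{-n}\omega(\cdot/t)$. Consider
$$v=|\cdot|^{-\sigma}*\big(\alpha\omega_t+(1-\alpha)\omega_{1/t}\big)-I.$$
As $t\to0$, this tends to $\alpha r^{-\sigma}-I$ in $C^2_{\rm loc}(0,\infty)$. So we can choose $\alpha=\alpha(t)\to\alpha_0$ with $v'(1)=0$.

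For small $t$, the function $v$ is positive on a fixed small ball about $0$. Also $v\ge-I$, and $I$ tends to zero at infinity. By (8), $v$ thus has a unique, nondegenerate, negative minimum at $r=1$. Fix such a $t$, and set $\Psi=1+v/|v(1)|$.

The first inequality in (7) is immediate. For the second, note that the source of $v$ is radial, has total mass zero, and has $j$-th derivatives $O(|y|^{-n-1-j})$ at infinity. Split the convolution smoothly at $|y|\approx|x|/2$. In the inner part expand the kernel to second order in $y$, and in the outer part put the derivatives on the source. Both parts are $O(|x|^{-\sigma-1-j})$.

**Step 2: many small spheres.** Let $\{x_i\}$ be a maximal $\rho$-separated set, let $r_i=d(\cdot,x_i)$, and define $\varepsilon\ll\rho$ by $\varepsilon^{\sigma+1}=\rho^{n+1/2}$. Let $\Psi_\delta$ be a radial mollification of $\Psi$ at radius $\delta$. With a fixed cutoff $\chi$ supported below the injectivity radius, put
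$$W_i=\chi(r_i)\big(1-\Psi_\delta(r_i/\varepsilon)\big),\qquad f_\delta=\prod_i(1-W_i),\qquad\Sigma=\bigcup_i\{r_i=\varepsilon\}.$$
Where $d_\Sigma>\delta$, (7) gives, with constants independent of $\rho$ and $\delta$,
$$|\nabla^jW_i|\le \frac{C\varepsilon^{\sigma+1}}{(\varepsilon+r_i)^{n}}\quad(j<2k),\qquad -PW_i\ge\frac{c\,\varepsilon^{\sigma+1}}{(\varepsilon+r_i)^{n+1}}-\frac{C\varepsilon^{\sigma+1}}{(\varepsilon+r_i)^{n}}.$$

At such a point let $x_i$ be a nearest centre, and put $\Phi=\prod_{j\ne i}(1-W_j)$. We have
$$\varepsilon^{\sigma+1}\sum_{j\ne i}r_j^{-n}\le C\rho^{1/2}|\log\rho|.$$
Hence $\Phi-1$ and its derivatives of order less than $2k$ are $o(1)$ as $\rho\to0$. The Leibniz rule and the lower bound for $-PW_j$ give $P\Phi\ge-C$. Since $1-W_i$ is nonnegative and bounded, and $r_i\le\rho$,
$$Pf_\delta\ge-\Phi\,PW_i-C-C\varepsilon^{\sigma+1}(\varepsilon+r_i)^{-n}\ge c\rho^{-1/2}-C.$$
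The functions $f_\delta$ are uniformly bounded. So we can fix $\rho$ such that $L_0f_\delta\ge1$ on $\{d_\Sigma>\delta\}$.

With $\rho$ fixed, $\|f_\delta\|_{C^{2k}}\le C/\delta$. Also $f_\delta$ differs by $O(\delta^2)$ from the unmollified product, which is comparable to $d_\Sigma^2$. ∎

**Proposition 4.** *There is a smooth function $V\ge V_0$ for which*
$$Pu+u^p=Vu\tag{9}$$
*has no nonzero nonnegative weak solution in $H^k$.*

*Proof.* Choose $K$, independent of $\delta$, such that $F=f_\delta-K\delta^2$ satisfies $F\le-\delta^2$ on $\{d_\Sigma\le\delta\}$. Then
$$\{F<0\}\subset\{d_\Sigma\le C\delta\},\qquad L_0F\ge1-C\delta^{-1}\mathbf 1_{\{d_\Sigma\le\delta\}}.$$
Put $A=\delta^{-7/2}$. Choose a smooth $\chi:M\to[0,1]$ equal to $0$ on $\{F\ge0\}$ and to $1$ on $\{F\le-1/A\}$. Set $V=V_0+A\chi$, and let $u\ge0$ solve (9).

We first show that, for small $\delta$,
$$\sup u^{p-1}\le A/2.\tag{10}$$
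Fix $K_0>0$ with $P+K_0$ invertible. Its Green function is positive near the diagonal. Test (9) with this Green function, cut off to a small ball $B_r(x)$, and discard the term $-u^p$. This gives
$$u(x)\le C\int_{B_r(x)}d(x,y)^{-\sigma}(V+K_0)u\,dy+Cr^{-n}\int_{B_r(x)}u.\tag{11}$$
Iterating (11) with the Riesz potential estimates shows that $u$ is bounded.

Slicing by hypersurfaces parallel to $\Sigma$, we get
$$\int_{B_r(x)}d(x,y)^{-\sigma}(V+K_0)\,dy\le C(r^{2k}+A\delta r^{2k-1}).$$
Take $r=c(A\delta)^{-1/(2k-1)}$ with $c$ small. The first term in (11) can then be absorbed, so
$$\sup u\le C\sup_xr^{-n}\int_{B_r(x)}u.$$
On the other hand, testing (9) with a cutoff at scale $r$ gives
$$r^{-n}\int_{B_r(x)}u^p\le C(r^{-2k}+A\delta/r)\sup u\le Cr^{-2k}\sup u.$$
By Hölder's inequality, $\sup u^{p-1}\le Cr^{-2k}\le C\delta^{-10/3}$. Since $10/3<7/2$, this proves (10).

Now test (9) with $F$:
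$$\int_Mu\,\mathcal I=0,\qquad\mathcal I=L_0F+F(u^{p-1}-A\chi).$$
There are three regions.

- Where $F\ge0$, we have $\chi=0$, so $\mathcal I\ge1$.
- Where $-1/A<F<0$, we have $d_\Sigma>\delta$, so (10) gives $\mathcal I\ge1/2$.
- Where $F\le-1/A$, (10) gives $\mathcal I\ge L_0F+A|F|/2$. This is at least $1$, because on $\{d_\Sigma\le\delta\}$ we have $A|F|\ge\delta^{-3/2}\gg\delta^{-1}$.

Thus $\mathcal I\ge1/2$ everywhere, and $u=0$. ∎

*Proof of Theorem A.* Call $L=P_g-V$ *obstructed* if:

(i) $Lw<0$ for some smooth $w>0$;

(ii) $Lu+u^p=0$ has no nonzero nonnegative solution in $H^k$.

If $P_g$ itself is obstructed, then (1) has no solution. Indeed, testing with $w$ excludes $c=0$ and $c=1$, and (ii) excludes $c=-1$.

Let $L$ be obstructed. Suppose that $g_j\to g$ uniformly, that $g_j$ is bounded in $C^k$, and that $P_{g_j}v\to Lv$ in $H^{-k}$ for all smooth $v$. We claim that $P_{g_j}$ is obstructed for large $j$.

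For (i), solve $(P_{g_j}+K)w_j=(L+K)w$ with $K$ large. By (3), $w_j\to w$ uniformly. Hence, for large $j$, we have $w_j>0$ and $P_{g_j}w_j=Lw+K(w-w_j)<0$.

For (ii), suppose there are nonzero solutions $u_j\ge0$ along a subsequence. Testing with $u_j$ gives
$$\|u_j\|_{H^k}^2+\int u_j^{p+1}\le C\int u_j^2.$$
So $t_j=\|u_j\|_2$ is bounded, and $u_j/t_j$ is bounded in $H^k$. Along a further subsequence, $t_j\to t$ and $u_j/t_j\rightharpoonup v\ge0$, with $\|v\|_2=1$ and $Lv+t^{p-1}v^p=0$. This contradicts (ii) for $L$ if $t>0$, and (i) if $t=0$. The claim follows.

With $V=0$, the claim shows that the metrics with obstructed $P_g$ form a $C^{2k}$-open set. For arbitrary $g$, the operator $P_g-V$ of Proposition 4 is obstructed, with $w=1$. Proposition 2 with $b=\sqrt V$, together with the claim, gives $C^{k-1}$-density. ∎

## 4. Proof of Theorem B

We realize the obstruction from the Paneitz kernel studied by Gover [Go]. Suppose $P_gw+Q_g=ce^{4w}$ with $c$ constant, and $P_g\phi=0$. Testing with $\phi$ and with $1$ gives
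$$\Big|\int Q_g\phi\Big|\le\|\phi\|_\infty\Big|\int Q_g\Big|.\tag{12}$$

Let $\Sigma_1$ be a hyperbolic surface of genus two, obtained by pinching one separating geodesic. Its first nonzero eigenvalue $\mu$ is simple and as small as we wish [Bu]. Let $\phi$ be a corresponding eigenfunction. Let $\Sigma_2$ be the Bolza surface, whose first nonzero eigenvalue exceeds $3$ [Je].

Give $\Sigma_1\times\Sigma_2$ the product metric $g_t$ with curvatures $-1$ and $-t$. Then $Q_{g_t}=(4t-t^2-1)/3$. The operator $P=\Delta^2+\operatorname{div}((4A-2Jg)\nabla\,\cdot)$ has eigenvalues
$$(\mu_1+\mu_2)^2+\tfrac{2-4t}3\mu_1+\tfrac{2t-4}3\mu_2,$$
where $\mu_1,\mu_2$ run over the Laplace eigenvalues of the two factors.

Put $t_*=(2+3\mu)/4$. This is close to $1/2$, so $Q_*=Q_{g_{t_*}}>0$. For $t$ near $t_*$, the lowest eigenvalue of $P_{g_t}$ on $1^\perp$ is simple, has eigenfunction $\phi$, and changes sign at $t_*$.

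Apply Proposition 2 to the family $g_t$, with
$$b^2=Q_*\Big(1-\frac{\phi}{2\|\phi\|_\infty}\Big).$$
The lowest eigenvalues on $1^\perp$ converge uniformly in $t$. The upper bound follows by testing with $\phi$, and the lower bound from (3) and weak compactness of eigenfunctions.

Hence there are $t_\lambda\to t_*$ such that the Paneitz operator of $(g_{t_\lambda})_\lambda$ has a nonzero kernel element $\phi_\lambda\perp1$. After normalization, $\phi_\lambda\to\phi$ weakly in $H^2$, and uniformly by (3). The $Q$-curvatures $Q_\lambda$ of these metrics converge in $H^{-2}$ to $Q_*\phi/(2\|\phi\|_\infty)$. So $\int Q_\lambda\to0$, while $\int Q_\lambda\phi_\lambda$ has a positive limit. Thus (12) fails for large $\lambda$. ∎

## 5. Negative mass

We prove Theorem C(1). The aim is a Green function dominated by
$$\Lambda\,\phi(x)\phi(y)\big(1-\psi(x)\psi(y)\big),$$
where $\phi>0$, $0\le\psi\le1$, and $\psi=1$ at exactly one point.

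We use a finite-dimensional reduction. Let $L$ be symmetric with kernel $E$, and let $\Pi$ be the orthogonal projection onto $E$. For a symmetric operator $L'$ such that $R'=(L'+\Pi)^{-1}$ exists, put
$$\mathcal M(L')=I-\Pi R'|_E\in\operatorname{Sym}(E).$$
Then $\ker L'=R'(\ker\mathcal M(L'))$. If $\mathcal M(L')$ is invertible,
$$(L')^{-1}=R'+R'\,\mathcal M(L')^{-1}\Pi R'.\tag{13}$$
The derivative of $W\mapsto\mathcal M(L-W)$ at $W=0$ is $-\Pi W\Pi$.

### Step 1. A path along which the index changes

Let $\mathcal U$ be the open set of metrics with $Q>0$ and, if $k\ge3$, with positive scalar curvature. Put $L_g=P_g-P_g1$. Let $\nu(g)\ge1$ be its nullity and $\operatorname{ind}(g)$ its number of negative eigenvalues. We find a manifold and a path in $\mathcal U$ from $g_0$ to $g_1$ with
$$\operatorname{ind}(g_1)>\operatorname{ind}(g_0)+\nu(g_0).\tag{14}$$
This inequality is stable under small perturbations of the endpoints. (Eigenvalues below that of the constants were used in [GLW] to disprove a maximum principle.)

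**Case $k\ne3$.** Put $s=\sigma/2$ and $\ell=\lfloor s\rfloor+3$. Let $N^{\ell+1}=\Sigma^2\times X^{\ell-1}$ be a product of closed hyperbolic manifolds, scaled so that $\operatorname{Ric}=-\ell g_N$. Let $M=S^{n-\ell-1}\times N$, with the unit sphere metric. Here $n-\ell-1=\lceil s\rceil+2k-4\ge1$.

On functions of $N$ we have $P=F(-\Delta_N)$, where
$$F(\mu)=\prod_{j=0}^{k-1}\big(\mu+(s+2j)(s+2j-\ell)\big).$$
This is a case of the factorization in [CM], and it can be checked directly. The Poincaré metric $dt^2+\sinh^2t\,g_S+\cosh^2t\,g_N$ shows that $F$ is a universal polynomial. For $N=\mathbb H^{\ell+1}$, the product metric is $y^{-2}g_{\mathbb R^n}$, where $y$ is the distance to $\mathbb R^\ell$. Applying $(-\Delta)^k$ to powers of $y$ gives the formula.

Since $2<\ell-s<4$, exactly two factors of $F(0)$ are negative, so $Q>0$. Also $F$ vanishes at $s(\ell-s)$, and $s(\ell-s)>\ell/4$. When a geodesic of $\Sigma$ is pinched, the number of its eigenvalues in any open subinterval of $(\ell/4,\infty)$ tends to infinity [JZ]. So the index tends to infinity, which gives (14). For $k\ge4$ we have $n-\ell-1\ge\ell+1$, so the scalar curvature is nonnegative.

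**Case $k=3$.** Let $M=S^1\times T^{n-6}\times S^2\times X^3$, with flat torus and with constant curvatures $3$ on $S^2$ and $-1$ on $X$. The scalar curvature is zero. The Schouten tensor is parallel, with $\operatorname{tr}A^3=30(n-2)^{-3}$, and the Bach tensor is $B=nA^2-|A|^2g$. The explicit sixth-order formulas [GKW1, §10] give
$$Q=48\sigma_3(A)+\tfrac{16}{n-4}\langle A,B\rangle=\tfrac{32(n-2)}{n-4}\operatorname{tr}A^3>0.$$
They also show that $L_g$ acts on a mode of frequency $\xi$ on $S^1$ by
$$-\big(4(n-4)+\tfrac{16}{n-4}\big)|A|^2\xi^2+O(\xi^4).$$
Lengthening the circle therefore gives (14).

In both cases, when $k\ge3$ we shrink the sphere factor slightly along the whole path. The scalar curvature becomes positive, while $Q>0$ and (14) persist.

### Step 2. A kernel of dimension exactly two

Approximate the path by a smooth path $g_s$ of real-analytic metrics. Suppose that $\nu=\max_s\nu(g_s)\ge3$.

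At a parameter where this maximum is attained, $E=\ker L_{g_s}$ consists of analytic functions and contains $1$. Fix a monomial order on Taylor series at a point. The initial exponents of the nonzero elements of $E$ form a set $S$ with $\nu$ elements. So the span $E\cdot E$ of products has dimension at least $|S+S|\ge2\nu-1$. It follows that $W\mapsto\Pi W\Pi$ has rank
$$\dim(E\cdot E)-\nu\ge2$$
on $E^\perp$.

The nullity of the metric $(1+tw)^{4/\sigma}g_s$ is that of
$$P-\frac{P(1+tw)}{1+tw}=L_{g_s}-t\,(L_{g_s}w)+O(t^2).$$
As $w$ runs over analytic functions, the potentials $L_{g_s}w$ are dense in $E^\perp$. By compactness, we can choose finitely many analytic $w_i$ so that, in the family
$$g_{s,t}=\Big(1+\sum t_iw_i\Big)^{4/\sigma}g_s,\qquad |t|\text{ small},$$
the parameters of nullity $\nu$ lie in finitely many submanifolds of codimension two. For almost every small $t$, the path $s\mapsto g_{s,t}$ misses them.

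Repeating this, we obtain a path with nullity at most two. By (14) the nullity cannot be identically one. So there is an analytic $g\in\mathcal U$ with
$$\ker(P_g-V)=\operatorname{span}(1,\psi),\qquad V=P_g1>0,\qquad\psi\text{ nonconstant}.$$

### Step 3. A unique nondegenerate maximum

Write $L=P_g-V$ and $R=(L+\Pi)^{-1}$. Normalize $\max\psi=1$, and let $Z=\{\psi=1\}$.

The functions $1,\psi,\psi^2$ are linearly independent. Let $W_1,\dots,W_l$ be smooth and orthogonal to them. The implicit function theorem gives potentials $W_t=\sum t_iW_i+O(|t|^2)$ with $\mathcal M(L-W_t)=0$. With $R_t=(L-W_t+\Pi)^{-1}$, the kernel of $L-W_t$ is spanned by $R_t1>0$ and $R_t\psi$. Their ratio $\psi_t=R_t\psi/R_t1$ satisfies
$$\partial_{t_i}\psi_t(x)\big|_{t=0}=\int R(x,y)\big(\psi(y)-\psi(x)\big)W_i(y)\,dy.$$

These variations separate the points of $Z$. Otherwise, for some $x\ne x'$ in $Z$, the function $(R(x,\cdot)-R(x',\cdot))(\psi-1)$ would be a quadratic polynomial in $\psi$. On the dense set $\{\psi<1\}$, the difference $R(x,\cdot)-R(x',\cdot)$ would then be a rational function of $\psi$. It would have a single limit in $[-\infty,\infty]$ as $\psi\uparrow1$. But it tends to $+\infty$ at $x$ and to $-\infty$ at $x'$.

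The same argument shows that the variations detect every tangent vector $v\ne0$ at $x\in Z$. Indeed, $d\psi(x)=0$, and $\partial_vR(x,y)$ tends to opposite infinities as $y\to x$ in cones around $v$ and $-v$.

By compactness, finitely many $W_i$ make $x\mapsto\partial_t\psi_t(x)$ an embedding of a fixed neighbourhood of $Z$, for all small $t$. By parametric transversality, $\psi_t$ is Morse on this neighbourhood for almost every $t$. The Lipschitz function $t\mapsto\max\psi_t$ is differentiable almost everywhere. Where it is differentiable, its gradient equals $\partial_t\psi_t(x)$ for every maximum point $x$, so the maximum point is unique.

After renaming, we have $V>0$ and:

$(\ast)$ $\ker(P_g-V)=\operatorname{span}(\phi,\phi\psi)$, where $\phi>0$ and $\psi$ has a unique maximum point $o$, which is nondegenerate.

In the next two steps we use the family
$$V_t=V(1+t_0+t_1\psi+t_2\psi^2),\qquad t\in\mathbb R^3\text{ small}.$$
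The Gram matrix $\big(\int V\phi^2\psi^{i+j}\big)_{0\le i,j\le2}$ is positive definite. Hence $t\mapsto\mathcal M(P_g-V_t)$ is a local diffeomorphism from $\mathbb R^3$ to $\operatorname{Sym}(E)$ at $0$.

### Step 4. Flattening near the maximum

Property $(\ast)$ is preserved by conformal change, with $V$ multiplied by the appropriate positive factor. So we may assume $\operatorname{Ric}_g(o)=0$. Let $\chi$ be a radial cutoff, equal to $1$ on $B_1$ and supported in $B_2$. In normal coordinates at $o$ put
$$g^\rho=g+\chi(x/\rho)(g_{\mathbb R^n}-g),\qquad V^\rho_t=(1-\chi(x/\rho))^2V_t.$$
Let $D$ be the resulting change of the operator. On $B_{2\rho}$ we have $\|Df\|_{(0)}\le C\rho^{2-2k}\|f\|_{(2k)}$.

After rescaling $B_{2\rho}$ to unit size, the term of order $\rho^2$ in $g^\rho$ has the form (6), so it is TT. Lemma 1 gives $\|D1\|_{(0)}\le C\rho^{3-2k}$. Therefore $\|Df\|_{(0)}\le C\rho^{3-2k}$ for $f$ in any bounded subset of $C^\infty(M)$.

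By (4) and (5), the functions $(P_g-V_t+\Pi)^{-1}e$, for $e\in E$, change by $O(\rho^{3-j})$ in $C^j$ for $j=0,1,2$. In particular $\mathcal M$ changes by $O(\rho^3)$. By Brouwer's theorem the new $\mathcal M$ has a zero $t=O(\rho^3)$.

The new ratio $\psi$ is within $O(\rho^2)$ of the old one in $C^1$, and within $O(\rho)$ in $C^2$. Its maximum is thus unique, nondegenerate, and at distance $O(\rho^2)$ from $o$. In particular it lies inside $B_\rho$.

Fix a small $\rho$ and rename. Now $(\ast)$ holds with $V=b^2$, where $b$ is smooth. On a ball $B$ about $o$, the metric is Euclidean and $b=0$. The Gram matrix is still positive definite.

### Step 5. The Green function

Apply Proposition 2 to the potentials $V_t$, for $|t|\le t_*$ with $t_*$ small. This gives metrics $g_{\lambda,t}$ that are Euclidean on $B$.

By (3) and weak compactness, $R_{\lambda,t}=(P_{g_{\lambda,t}}+\Pi)^{-1}$ exists for large $\lambda$, and
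$$R_{\lambda,t}e\to(P_g-V_t+\Pi)^{-1}e\qquad(e\in E)$$
uniformly on $M$ and in $t$. Inside $B$ the convergence is smooth, by interior regularity. For $t_*$ small and one fixed large $\lambda$, we therefore have:

- $\phi_t=R_{\lambda,t}\phi$ is positive;
- $R_{\lambda,t}(\phi\psi)/\phi_t$ has a unique maximum point $o_t$, lying in a fixed compact subset of $B$;
- $t\mapsto\mathcal M(P_{g_{\lambda,t}})$ has nonzero degree about $0$ on $\{|t|\le t_*\}$.

Let $\psi_t$ be the increasing affine rescaling of this ratio with range $[0,1]$. Given constants $\Lambda>T>0$, let $\mathcal A(t)\in\operatorname{Sym}(E)$ be the value of $\mathcal M$ for which (13) reads
$$G(x,y)=R_{\lambda,t}(x,y)+\phi_t(x)\phi_t(y)\Big[\Lambda\big(1-\psi_t(x)\psi_t(y)\big)-T\Big].\tag{15}$$
In the basis $\phi_t,\phi_t\psi_t$, the last term has matrix $\operatorname{diag}(\Lambda-T,-\Lambda)$. So $\mathcal A$ is continuous, and $\mathcal A=O(1/\Lambda)$ for fixed $T$. By the degree property, for every large $\Lambda$ there is a $t$ with $\mathcal M(P_{g_{\lambda,t}})=\mathcal A(t)$. For this $t$, the operator is invertible and its Green function is (15).

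The mass at $o_t$ is
$$(R_{\lambda,t}-\Gamma)(o_t,o_t)-T\phi_t(o_t)^2.$$
Fix $T$ so large that this is negative for all $|t|\le t_*$. Next choose $r_0>0$ such that $R_{\lambda,t}(x,y)>T\phi_t(x)\phi_t(y)$ for all $t$ whenever $d(x,y)<r_0$. Then $G>0$ at those pairs.

For $d(x,y)\ge r_0$, uniqueness of the maximum and compactness give $1-\psi_t(x)\psi_t(y)\ge c>0$. So $G>0$ everywhere once $\Lambda$ is large.

Steps 4 and 5 changed the metric only conformally or by amounts that can be taken arbitrarily small in $C^1$. For $k\ge3$ the Yamabe invariant therefore stays positive. This proves Theorem C(1). ∎

## 6. Proof of Theorem D

We add infinitely many perturbations accumulating at $o$, as in Brendle's examples [Br]. To obtain a smooth limit in low dimensions, we cancel successive Taylor coefficients of the mass, in the manner of Borel's lemma. Below, $\mathcal K$ denotes a compact family of smooth metrics satisfying (H), all Euclidean on a fixed ball.

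### 6.1. Changing the mass

**Lemma 5.** *Fix distinct unit vectors $z_1,\dots,z_l$ and a real number $\nu\ge0$. Let $\xi$ range over a compact subset of the Euclidean ball, and let the numbers $\mu_i\ge0$ range over a bounded set. Put $y_i=\xi+\rho z_i$ and $r(x)=\min_i|x-y_i|$.*

*For $g\in\mathcal K$ and small $\rho$ there is a metric $g'$, continuous in $(g,\mu)$ and equal to $g$ outside the balls $B(y_i,\rho^{3/2})$, with the following properties. They hold uniformly as $\rho\to0$.*

1. *$g'-g\to0$ in $C^j$ for $j\le\nu/3$.*
2. *$P_{g'}$ is invertible, and $G_{g'}-G_g=o(1)\,d^{-\sigma}$. The quadratic form of the conformal Laplacian changes by $o(1)\|\cdot\|_{H^1}^2$.*
3. *For each $j$, where $\rho/2\le r(x)\le\rho^{1/4}$,*
$$\nabla^j\Big(m_{g'}-m_g-\rho^{\nu+2\sigma}\sum_i\mu_i|x-y_i|^{-2\sigma}\Big)=o\big(\rho^{\nu+2\sigma}r^{-2\sigma-j}\big).$$

*Proof.* Put $\varrho=\rho^{3/2}$ and $a=\rho^{\nu/2+\sigma/4}$, so that $a^2\varrho^\sigma=\rho^{\nu+2\sigma}$. Choose $J$ with $\rho^J=o(a)$. Let $h_0$ be $\Delta^J$ of a nonzero tensor (6) supported in the unit ball. Then $h_0$ is TT and orthogonal to polynomials of degree less than $2J$. Normalize it by $\kappa\gamma^2\int|\nabla^kh_0|^2=1$. Set
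$$g'=g\,e^h,\qquad h=a\sum_i\sqrt{\mu_i}\,h_0\big((x-y_i)/\varrho\big),\qquad D=P_{g'}-P_g.$$
Part 1 is immediate. The assertion on the conformal Laplacian follows from (2) and $\|u\|_{L^2(B_\varrho)}\le C\varrho\|u\|_{H^1}$.

For the rest of part 2, insert the balls one at a time. Each insertion uses only the bound $|G|\le Cd^{-\sigma}$ and flatness near the new ball. Invertibility follows from (5). If $d(x,y_i)\ge2\varrho$, then (4) and (5) bound the change of $G(x,x')$ by
$$Ca\varrho^\sigma d(x,y_i)^{-\sigma}(\varrho+d(x',y_i))^{-\sigma}\le Ca\,d(x,x')^{-\sigma}.$$

By symmetry, only the case $x,x'\in B(y_i,2\varrho)$ remains. Take a parametrix $E_x$ supported in $B(y_i,4\varrho)$, with $PE_x=\delta_x+F_x$ and $\|F_x\|_{(0)}\le C\varrho^{-n}$. The rescaled metrics tend smoothly to the Euclidean one. So the insertion changes $E_x$ by $o(1)d^{-\sigma}$, and $F_x$ by $o(\varrho^{-n})$ in $\|\cdot\|_{(0)}$. The identity $G(x,\cdot)=E_x-GF_x$, with (4) and (5), completes part 2.

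For part 3, write $G_x=G_g(x,\cdot)$. The resolvent identity gives
$$m_{g'}(x)-m_g(x)=-\langle G_x,DG_x\rangle+\langle DG_x,G_{g'}DG_x\rangle.\tag{16}$$
On $B(y_i,\varrho)$ we have $G_x=G_g(x,y_i)+O(\rho^{1/2}r^{-\sigma})$ in all rescaled norms. By Lemma 1, $D1=O(a^2\varrho^{-2k})$. Hence $DG_x=o(a\varrho^{-2k}r^{-\sigma})$, and the last term of (16) is $o(a^2\varrho^\sigma r^{-2\sigma})$.

The part of $\langle G_x,DG_x\rangle$ linear in $h$ has the form $\int\langle h,S\rangle$. Here $S$ is a sum of products $\partial^\alpha G_x\partial^\beta G_x$ with $|\alpha|+|\beta|=2k$. By the vanishing moments of $h_0$, this part is
$$O(a\varrho^\sigma r^{-2\sigma}\rho^J)=o(a^2\varrho^\sigma r^{-2\sigma}).$$
By Lemma 1, the remaining part is
$$-\gamma^{-2}a^2\varrho^\sigma\sum_i\mu_iG_g(x,y_i)^2+o(a^2\varrho^\sigma r^{-2\sigma}).$$
Since $G_g(x,y_i)\sim\gamma|x-y_i|^{-\sigma}$, this proves part 3 for $j=0$. Each $x$-derivative of $G_x$ obeys the same estimates with an extra factor $r^{-1}$. This gives the general case. ∎

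### 6.2. Producing a solution

**Lemma 6.** *Let $\xi$ be the centre of a ball on which all metrics of $\mathcal K$ are Euclidean, and let $\eta>0$. Among the smooth metrics Euclidean on this ball, there are a $C^{2k}$-neighbourhood $\mathcal O$ of $\mathcal K$ and a continuous map $\mathbf b:\mathcal O\to\mathbb R^{1+n}$ such that:*

- *$|\mathbf b(g)-(m_g(\xi),\nabla m_g(\xi))|<\eta$ for $g\in\mathcal K$;*
- *if $g\in\mathcal O$ satisfies (H) and $\mathbf b(g)=0$, then $P_gu=u^p$ has a smooth positive solution with $\max u>1/\eta$.*

*Proof.* Take $\xi=0$ and write $m=m_g(0)$. Let $U=c\,\varepsilon^{\sigma/2}(\varepsilon^2+|x|^2)^{-\sigma/2}$ solve $(-\Delta)^kU=U^p$, and define $\alpha>0$ by $\int U^p=\alpha\varepsilon^{\sigma/2}$. Put $Z_0=\varepsilon\partial_\varepsilon U$ and $Z_i=\varepsilon\partial_iU$. Let $\chi$ be a radial cutoff in the Euclidean ball, equal to $1$ on a smaller ball $B'$.

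Put $v=G_g(\chi U^p)>0$. On $\operatorname{supp}\chi$, the function $v$ is comparable to $U$. Off $B'$ it is $O(\varepsilon^{\sigma/2})$. Since $2k>2$, the density $U^p$ has finite second moments. So on $\operatorname{supp}\chi$,
$$\varphi:=v-U=\alpha\varepsilon^{\sigma/2}\Big(m+\tfrac12\nabla m_g(0)\cdot x+O(\varepsilon^2+|x|^2)\Big).\tag{17}$$
The error $e=Pv-v^p$ equals $-pU^{p-1}\varphi+O(U^{p-2}\varphi^2)$ on $B'$, and is $O(\varepsilon^{\sigma/2+2k})$ elsewhere. Using $U^{p-1}=c\varepsilon^{2k}(\varepsilon^2+|x|^2)^{-2k}$, $\sigma\ge1$ and $2k\ge4$, direct integration gives
$$\|e\|_{\frac{2n}{n+2k}}^2+\int_{B'}U^{p-1}\varphi^2\le C\theta^2,\qquad\theta^2:=\varepsilon^{\sigma+1}m^2+\varepsilon^{\sigma+3}.\tag{18}$$

Let $X\subset H^k$ be the $L^2$-orthogonal complement of the functions $\chi U^{p-1}Z_i$, $0\le i\le n$. For small $\varepsilon$, the operator $P-pv^{p-1}:X\to X^*$ is uniformly invertible. Otherwise there would be unit vectors $w_j$ that are asymptotically in its kernel, with $\varepsilon_j\to0$. Their weak limit on $M$ vanishes, since $\ker P=0$. Their rescaled weak limit vanishes, since the finite-energy kernel of $(-\Delta)^k-pU^{p-1}$ is spanned by the $Z_i$ [BWW]. Then $\int v^{p-1}w_j^2\to0$, and (3) gives $w_j\to0$, a contradiction.

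The contraction principle now yields $w\in X$, with $\|w\|_{H^k}\le C\theta$, such that $u=v+w$ satisfies
$$Pu-|u|^p\in\operatorname{span}\{\chi U^{p-1}Z_i\}.$$
This $u$ solves $Pu=|u|^p$ exactly when all the numbers $B_i=\int(Pu-|u|^p)\chi Z_i$ vanish.

Since $|\chi Z_i|\le Cv$, the terms of $B_i$ nonlinear in $w$ are $O(\theta^2)$. The linear term is
$$\int w\big(p(U^{p-1}-v^{p-1})\chi Z_i+[P,\chi]Z_i\big).$$
It is $O(\theta^2+\varepsilon^{\sigma/2}\theta)$ for $i=0$, and $O(\theta^2+\varepsilon^{\sigma/2+1}\theta)$ for $i\ge1$.

The remaining term $\int e\chi Z_i$ is computed from (17), (18), parity, and the identities
$$p\int U^{p-1}Z_0=\tfrac\sigma2\alpha\varepsilon^{\sigma/2},\qquad p\int U^{p-1}Z_ix_j=-\alpha\varepsilon^{\sigma/2+1}\delta_{ij}.$$
The result, uniformly on $\mathcal K$, is
$$b_0:=-\frac{2B_0}{\sigma\alpha^2\varepsilon^\sigma}=m+o(1),\qquad\beta_i:=\frac{2B_i}{\alpha^2\varepsilon^{\sigma+1}}=\partial_im_g(0)+O(m^2)+o(1).$$

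Choose a continuous $\zeta:\mathbb R\to[0,1]$ with $\zeta(0)=1$ and sufficiently small support. Define
$$\mathbf b=\big(b_0,\ \zeta(b_0)\beta+(1-\zeta(b_0))\nabla m_g(0)\big).$$
For small $\varepsilon$ this has the required accuracy, and $\mathbf b=0$ forces all $B_i$ to vanish. With $\varepsilon$ fixed, the contraction and $\mathbf b$ depend continuously on $g$ in a $C^{2k}$-neighbourhood of $\mathcal K$.

An $H^k$ solution of $Pu=|u|^p$ is classical [Maz]. Under (H), a nonzero solution is positive, and hence smooth. Finally, $\int_{B_\varepsilon}|u|^{p+1}\ge c$ gives $\max u\ge c\varepsilon^{-\sigma/2}$. ∎

### 6.3. The induction

Use Euclidean coordinates centred at $o$. For metrics Euclidean near $0$, put
$$c_0=m(0)\in\mathbb R,\qquad c_N=\partial_1^{N-1}\nabla m(0)\in\mathbb R^n\quad(N\ge1).$$

At each stage we have a continuous family $g_\tau$, with $\tau$ in a finite-dimensional box. Its members satisfy (H) and are Euclidean on a common ball about $0$. To each coordinate $\tau_i$ we attach a real function $\Phi_i$ of the metric, such that
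$$\Phi_i(g_\tau)<0\ \text{ on the lower } i\text{-th face},\qquad\Phi_i(g_\tau)>0\ \text{ on the upper } i\text{-th face}.\tag{19}$$
Each move applies Lemma 5 to the whole current family and may add coordinates.

**Stage 0.** Take $\xi=0$, $\nu=0$ and one vector $z_1$. The new coordinate is $\mu_1\in[0,2|m_g(o)|]$, and its function is $c_0=m_g(o)+\mu_1+o(1)$. Condition (19) holds because $m_g(o)<0$.

**Stage $N\ge1$, move (a): control of $c_N$.** Put
$$\mathbf v(z)=\partial_1^{N-1}\nabla_x|x-z|^{-2\sigma}\big|_{x=0}.$$
For $w\ne0$, the function $w\cdot\mathbf v(z)$ is the derivative in the direction $w$ of a nonzero function decaying at infinity. So it takes both signs. By homogeneity and convex separation, there are finitely many unit vectors $z_i$ such that the $\mathbf v(z_i)$ positively span $\mathbb R^n$.

Choose $T>\sup_\tau|c_N(g_\tau)|$. For $\tau'\in[-1,1]^n$, choose continuous functions $\mu_i(\tau')\ge0$ with $\sum\mu_i(\tau')\mathbf v(z_i)=T\tau'$. Apply Lemma 5 with $\xi=0$ and $\nu=N$. This changes $c_N$ by $T\tau'+o(1)$, and $c_0,\dots,c_{N-1}$ by $o(1)$. Attach the components of $c_N$ to the new coordinates $\tau'$. They satisfy (19).

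If $N\ge12k$, we make two more moves.

**Move (b): a negative next coefficient.** By the same sign argument, some unit vector $z$ has $\partial_1^{N+1}|x-z|^{-2\sigma}|_{x=0}<0$. Apply Lemma 5 with this $z$, with $\xi=0$, $\nu=N+1$ and a fixed large $\mu$. On the whole family we obtain
$$\omega(\tau):=-\frac{\partial_1^{N+1}m(0)}{(N+1)!}\in[\omega_1,\omega_2]\subset(0,\infty).$$
The quantities $c_0,\dots,c_N$ change by $o(1)$.

**Move (c): a new solution.** Let $\xi=se_1$ with $s>0$ small. Let $\mathcal T\in\mathbb R^{1+n}$ consist of the Taylor polynomials at $0$ of $m$ (of degree $N$) and of $\nabla m$ (of degree $N-1$), evaluated at $\xi$. It is a linear function of $c_0,\dots,c_N$. We have
$$(m,\nabla m)(\xi)-\mathcal T=\big(-\omega(\tau)s^{N+1}+O(s^{N+2}),\ O(s^N)\big).$$

Apply Lemma 5 at $\xi$, with $\rho=s^2$, $\nu=(N+1)/2$, the $2n$ vectors $\pm e_i$, and
$$\mu_i^\pm=\frac{\tau_0'\pm\tau_i'}{2n},\qquad\tau'_0\in[\omega_1/2,2\omega_2],\qquad|\tau'_i|\le\omega_1/2.$$
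Part 3 of the lemma at $x=0$ shows that $c_j$ changes by $O(s^{N+1+2\sigma-j})$. Together with part 3 at $x=\xi$, this shows that the new family satisfies
$$(m,\nabla m)(\xi)-\mathcal T=\Big(s^{N+1}\big(\tau'_0-\omega(\tau)+o(1)\big),\ \ s^{N-1}\big(\tfrac{2\sigma}n\tau'_i+o(1)\big)_{i=1}^n\Big).$$
For small $s$, these components satisfy (19) for the new coordinates.

Fix $s$. Apply Lemma 6 to the new family on $B(\xi,\rho/2)$, with $\eta<1/N$ smaller than the margins in these inequalities. This gives $\mathcal O_N$ and $\mathbf b_N$. Attach the components of $\mathbf b_N-\mathcal T$ to the new coordinates. All later perturbations are made inside $B(0,s/4)$.

**Choice of scales.** Every function attached so far depends continuously on the coefficients $c_j$ already controlled and on the maps $\mathbf b_j$ already defined. Each move changes those $c_j$ by $o(1)$. A move at stage $N$ changes the metric by $o(1)$ in $C^{\lfloor N/6\rfloor}$, hence in $C^{2k}$ once $N\ge12k$. By Lemma 5 we can therefore choose each scale so small that:

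- all earlier inequalities (19) persist;
- stage $N$ changes the metric by at most $2^{-N}$ in $C^{\lfloor N/6\rfloor}$, and all metrics stay uniformly positive definite;
- all families after stage $j$ stay in a fixed $C^{2k}$-closed subset of $\mathcal O_j$;
- $C^{-1}d^{-\sigma}\le G\le Cd^{-\sigma}$ throughout, with one constant $C$;
- the conformal Laplacians stay uniformly coercive, if the original one is coercive.

**Conclusion.** By (19) and the Poincaré–Miranda theorem, the family at stage $N$ contains a metric $g^{(N)}$ at which all attached functions vanish. Thus $c_0=\dots=c_N=0$ at $g^{(N)}$. Every Taylor term $\mathcal T$ then vanishes, so
$$\mathbf b_j(g^{(N)})=0\qquad(12k\le j\le N).$$

The perturbations made at each stage form a compact family, and the tails are uniformly summable in every $C^r$. So a subsequence of $g^{(N)}$ converges in $C^\infty$ to a smooth metric $\tilde g$. The uniform Green function bounds give (H) for $\tilde g$. Positivity of the Yamabe invariant, if assumed, also passes to the limit.

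By continuity, $\mathbf b_j(\tilde g)=0$ for every $j\ge12k$. Lemma 6 gives smooth positive solutions of $P_{\tilde g}u_j=u_j^p$ with $\max u_j>j$. This proves Theorem D, and with it Theorem C(2). ∎

## References

[ALL] R. Avalos, P. Laurain, J. Lira, *A positive energy theorem for fourth-order gravity*, Calc. Var. PDE 61 (2022).

[Br] S. Brendle, *Blow-up phenomena for the Yamabe equation*, J. Amer. Math. Soc. 21 (2008).

[Bu] P. Buser, *Geometry and Spectra of Compact Riemann Surfaces*, Birkhäuser, 1992.

[BWW] T. Bartsch, T. Weth, M. Willem, *A Sobolev inequality with remainder term and critical equations on domains with topology for the polyharmonic operator*, Calc. Var. PDE 18 (2003).

[CM] J. Case, A. Malchiodi, *A factorization of the GJMS operators of special Einstein products and applications*, J. London Math. Soc. 110 (2024).

[DK] H. Dong, D. Kim, *On the $L_p$-solvability of higher order parabolic and elliptic systems with BMO coefficients*, Arch. Ration. Mech. Anal. 199 (2011).

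[DM] Z. Djadli, A. Malchiodi, *Existence of conformal metrics with constant Q-curvature*, Ann. of Math. 168 (2008).

[FG] C. Fefferman, C. R. Graham, *The Ambient Metric*, Princeton University Press, 2012.

[GHL] M. Gursky, F. Hang, Y.-J. Lin, *Riemannian manifolds with positive Yamabe invariant and Paneitz operator*, IMRN (2016).

[GKW1] L. Gong, S. Kim, J. Wei, *Compactness and non-compactness theorems of the fourth- and sixth-order constant Q-curvature problems*, arXiv:2502.14237.

[GKW2] L. Gong, S. Kim, J. Wei, *Noncompactness for the constant $Q_{2N}$-curvature problem*, arXiv:2610.07992.

[GKW3] L. Gong, S. Kim, J. Wei, *An ambient metric framework for sharp compactness of the constant $Q_{2N}$-curvature problem*, arXiv:2611.06551.

[GLW] L. Gong, M. Li, J. Wei, *A counterexample to a strong maximum principle for the sixth-order GJMS operator*, arXiv:2608.24148.

[GM] M. Gursky, A. Malchiodi, *A strong maximum principle for the Paneitz operator and a non-local flow for the Q-curvature*, J. Eur. Math. Soc. 17 (2015).

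[Go] A. R. Gover, *Q curvature prescription; forbidden functions and the GJMS null space*, Proc. Amer. Math. Soc. 138 (2010).

[GZ] C. R. Graham, M. Zworski, *Scattering matrix in conformal geometry*, Invent. Math. 152 (2003).

[HY] F. Hang, P. Yang, *Q-curvature on a class of manifolds with dimension at least 5*, Comm. Pure Appl. Math. 69 (2016).

[Je] F. Jenni, *Über den ersten Eigenwert des Laplace-Operators auf ausgewählten Beispielen kompakter Riemannscher Flächen*, Comment. Math. Helv. 59 (1984).

[JZ] L. Ji, M. Zworski, *The remainder estimate in spectral accumulation for degenerating hyperbolic surfaces*, J. Funct. Anal. 114 (1993).

[Li] M. Li, *On the positivity of Yamabe invariant and Paneitz operator*, arXiv:2608.09279.

[Mat] Y. Matsumoto, *A GJMS construction for 2-tensors and the second variation of the total Q-curvature*, Pacific J. Math. 262 (2013).

[Maz] S. Mazumdar, *GJMS-type operators on a compact Riemannian manifold: best constants and Coron-type solutions*, J. Differential Equations 261 (2016).

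[MN] S. Mazumdar, C. B. Ndiaye, *Barycenter technique for the higher order Q-curvature equation*, arXiv:2603.06249.

[MP] S. Mazumdar, B. Premoselli, *Compactness of conformal metrics with constant Q-curvature of higher order*, arXiv:2510.00888.

[MV] S. Mazumdar, J. Vétois, *Existence results for the higher-order Q-curvature equation*, Calc. Var. PDE 63 (2024).
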